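\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{The root system of a rational bi-Hamiltonian structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Bi-Hamiltonian structures in $\ell$ fields with a given semisimple dispersionless limit
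depend on $\ell$ arbitrary functions, the central invariants, and in general they have infinite order.
We ask which of them can be written by means of differential operators,
or of rational matrix pseudodifferential operators.
We prove that every such structure with non-zero central invariants carries a finite crystallographic
root system. The roots are the zeros of the determinant of the symbol,
and their lengths give the central invariants.
For Frobenius manifolds with irreducible monodromy this leads to a complete classification,
with no bound on the order or on $\ell$:
the only examples are the Drinfeld-Sokolov structures, one reciprocal transform of each of them,
and the KdV--Camassa-Holm family.
In particular, the topological deformation of such a manifold can be brought to finite order only in types $A$, $D$, $E$.
\end{abstract}

\section{Introduction}\label{sec:1}

Let $M$ be a polydisc with coordinates $u_1,\dots,u_\ell$, and let $\mc V$ be the algebra of polynomials
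in the derivatives $u_i^{(n)}$, $n\geq1$, with coefficients holomorphic on $M$.
Denote by $\partial$ the total derivative.
The Poisson structures of the theory of integrable PDE's are matrix differential operators over $\mc V$ or,
more generally, \emph{rational} matrix pseudodifferential operators $H=AB^{-1}$, see \cite{DSK13}.
The least possible degree of $B$ is the singular degree of $H$, studied by Carpentier, De Sole and Kac \cite{CDSK13}.
It is zero exactly when $H$ is a differential operator.
The input of the Lenard-Magri scheme of integrability is a \emph{pencil} $H_2-zH_1$ of such Poisson structures,
and a basic problem is to find out which pencils exist.

There is a complete answer if operators of infinite order are admitted.
Following Dubrovin and Zhang \cite{DZ01}, one considers formal series
\begin{equation}\label{eq:1.1}
H_a=H_a^{[1]}+H_a^{[2]}+H_a^{[3]}+\dots\,,\qquad a=1,2\,,
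\end{equation}
where $H_a^{[j]}$ contains $j$ derivatives in total.
The leading terms are given by two flat metrics $g_1,g_2$ on $M$, and we assume that this pair is semisimple.
Up to Miura transformations, the pencils \eqref{eq:1.1} with given leading terms are classified by
$\ell$ functions of one variable, the \emph{central invariants} $c_i$, and these functions are arbitrary
\cite{LZ05,DLZ06,CPS18}.
Every semisimple Frobenius manifold provides leading terms,
and the choice $c_1=\dots=c_\ell=\frac1{24}$ is called its topological deformation.

This classification does not tell when the series \eqref{eq:1.1} can be made to terminate,
or to sum up to rational operators.
The known terminating examples are scarce. They include the KdV and Camassa-Holm pencils \cite{Lor02,LZ05}
and the Drinfeld-Sokolov pencils of simple Lie algebras \cite{DS85}.
For the latter, Dubrovin, Liu and Zhang \cite{DLZ08} found that the central invariants are proportional to the squared
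lengths of the simple coroots.
In the present paper we show that a root system is present in every example.

Let $\pi_a(u,k)$ be the symbol of $H_a$ on constant fields, and consider the equation
\begin{equation}\label{eq:1.2}
\det\big(\pi_2(u,k)-z\,\pi_1(u,k)\big)=0\,.
\end{equation}
Our first main result, Theorem \ref{thm:roots}, concerns an arbitrary rational pencil \eqref{eq:1.1} with non-zero
central invariants. It says that those solutions $k=\alpha(u,z)$ of \eqref{eq:1.2} which depend on $z$
are flat coordinates of the metric $g_2-zg_1$,
and that they form, with respect to this metric, the root system $\Delta$ of a semisimple Lie algebra.
Moreover, for suitable roots $\alpha_i$,
\begin{equation}\label{eq:1.3}
c_i(z)=-\frac1{12\,(\alpha_i,\alpha_i)_z}\,.
\end{equation}

Our second main result is Theorem \ref{thm:class}.
It applies to Frobenius manifolds, and more generally to exact pairs of metrics, with irreducible monodromy.
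It says that a rational pencil with non-zero central invariants is then Miura equivalent to one of the following:
\begin{enumerate}[(I)]
\item the Drinfeld-Sokolov pencil of a simple Lie algebra of rank $\ell$;
\item for $\ell\geq2$, the reciprocal transform of (I) defined by its Virasoro field;
\item for $\ell=1$, a pencil of the KdV--Camassa-Holm family.
\end{enumerate}
All these pencils have finite order, so in this setting the singular degree can always be brought to zero.
As a consequence, the topological deformation of such a Frobenius manifold is equivalent to one of finite order
precisely for the orbit spaces of types $A$, $D$, $E$ and their inversions (Corollary \ref{cor:ADE}).
Earlier classifications of finite order pencils fix the order in advance, see e.g.\ \cite{LOV26}.
I know of no previous result of the above kind.
For pairs of metrics that are not exact, or have reducible monodromy,
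we obtain the root system but no classification (see Remark \ref{rem:limits}).

The proof rests on two consequences of the Jacobi identity, established in Section \ref{sec:3}.
First, a simple zero of the determinant of the symbol is a flat coordinate.
Second, the exponential solutions of $H\xi=0$ form $\mf{sl}_2$-triples, and this forces the Cartan numbers to be integers.
The bracket used here is the isotropy bracket of Poisson geometry \cite{Wei83},
which was applied to finite-dimensional pencils in \cite{BI14}.
Equation \eqref{eq:1.2} and its invariance properties appear in \cite{DLZ08,LPR19},
and the reflection group of a Frobenius manifold is due to Dubrovin \cite{Dub96,Dub99}.
The classification also uses an inequality of Kamgarpour on eigenvectors of Weyl groups \cite{Kam15},
in the same way as it is used in \cite{KS19} for irregular connections.

\section{Poisson pencils with a dispersionless limit}\label{sec:2}

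\subsection{Formal and rational operators}\label{sec:2.1}

All statements are local, and we shrink $M$ when needed.
We grade $\mc V[\partial]$ by $\deg u_i^{(n)}=n$ and $\deg\partial=1$.
A \emph{formal operator} is a series $H=\sum_{j\geq0}H^{[j]}$,
where $H^{[j]}\in\Mat_{\ell\times\ell}\mc V[\partial]$ is homogeneous of degree $j$.
Formal operators form a ring, in which $H$ is invertible if the matrix $H^{[0]}$ is.

\begin{definition}\label{def:rational}
A formal operator $H$ has \emph{finite order} if it lies in $\Mat_{\ell\times\ell}\mc V[\partial]$.
It is \emph{rational} if $H=AB^{-1}$, where $A$ and $B$ have finite order and $B^{[0]}$ is invertible.
\end{definition}

Thus a rational formal operator is the long wave expansion of a rational matrix pseudodifferential operator,
such as $(1-\partial^2)^{-1}$.

For a column $P$ we denote by $X_P=\sum_{i,n}(\partial^nP_i)\,\partial/\partial u_i^{(n)}$
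the evolutionary vector field, and by $D_P$ the Frechet derivative.
A formal operator $H$ is a \emph{Poisson structure} if $H^*=-H$ and
\begin{equation}\label{eq:jacobi}
\sum_{\text{cyc}}\ \xi_1\cdot X_{H\xi_3}(H)\,\xi_2\quad\text{is a total derivative.}
\end{equation}
Here $\xi_1,\xi_2,\xi_3$ are columns of new differential indeterminates, and the sum is over their cyclic permutations.
Hamiltonian vector fields preserve $H$, see e.g.\ \cite[Ch.~7]{Olv93}.
In particular, for $\zeta\in\mb C^\ell$ and $P=H\zeta$,
\begin{equation}\label{eq:preserve}
X_P(H)=D_P\,H+H\,D_P^*\,.
\end{equation}

\subsection{Central invariants}\label{sec:2.2}

By a \emph{pencil} we mean a pair of formal operators \eqref{eq:1.1} such that $H_z=H_2-zH_1$ is a Poisson structure for all $z\in\mb C$,
and which is \emph{semisimple} in the following sense.
The coefficients $g_1,g_2$ of $\partial$ in $H_1^{[1]},H_2^{[1]}$ are, in suitable coordinates, the diagonal matrices
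\begin{equation}\label{eq:canonical}
g_1=\text{diag}(f_1,\dots,f_\ell)\,,\qquad g_2=\text{diag}(u_1f_1,\dots,u_\ell f_\ell)\,,
\end{equation}
where the functions $f_i$ do not vanish.
We use these coordinates, and we assume that the ranges of $u_1,\dots,u_\ell$ are disjoint discs.
The pencil is called a \emph{deformation} of the pair of contravariant metrics $(g_1,g_2)$.
It is rational (resp.\ of finite order) if both $H_1$ and $H_2$ are.
A \emph{Miura transformation} is a change of variables $u\mapsto\sum_{j\geq0}F^{[j]}$,
where $F^{[j]}\in\mc V^\ell$ has degree $j$ and $F^{[0]}$ is a change of coordinates on $M$.

Let $\pi_a(u,k)$ be obtained from $H_a$ by replacing $\partial$ with $k$, and all $u_i^{(n)}$, $n\geq1$, with $0$.
Then $\pi_a=kg_a+O(k^2)$ and $\pi_a(u,-k)=-\pi_a(u,k)^T$. Hence the series
\begin{equation}\label{eq:D}
D(u,k,z)=k^{-\ell}\det\big(\pi_2(u,k)-z\,\pi_1(u,k)\big)
\end{equation}
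is even in $k$, has degree $\ell$ in $z$, and equals $\prod_if_i(u_i-z)$ at $k=0$.
Its zeros in $z$ have the form
\begin{equation}\label{eq:lambda}
\lambda_i(u,k)=u_i+3f_ic_i\,k^2+O(k^4)\,,\qquad i=1,\dots,\ell\,.
\end{equation}
This defines the central invariants $c_i$, cf.\ \cite{DLZ08}.

\begin{theorem}[\cite{LZ05,DLZ06}]\label{thm:central}
The function $c_i$ depends only on $u_i$.
Two deformations of the same pair $(g_1,g_2)$ are related by a Miura transformation with $F^{[0]}=u$
if and only if they have the same central invariants.
\end{theorem}

We call a pencil \emph{dispersive} if none of the $c_i$ is identically zero.
We then assume that they have no zeros on $M$.

\subsection{Flat functions}\label{sec:2.3}

By \cite{DN83}, the metric $g_z=g_2-zg_1$ is flat away from the hypersurfaces $u_i=z$,
and $H_z^{[1]}(dp)=0$ if and only if the form $dp$ is parallel.
We call such functions $p(u)$ \emph{flat}.
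For fixed $z$, the germs of flat functions at a point form a space of dimension $\ell+1$, which contains the constants.
It carries the bilinear form $(p,p')_z=dp\cdot g_z\,dp'\in\mb C$.
If $(\alpha,\alpha)_z\neq0$, we let
$$
s_\alpha(p)=p-\frac{2(p,\alpha)_z}{(\alpha,\alpha)_z}\,\alpha\,.
$$
The next lemma is well known for Frobenius manifolds \cite{Dub96}.

\begin{lemma}\label{lem:reflection}
Fix $z$ and a point of the hypersurface $u_i=z$.
Near this point the flat functions are holomorphic on the double cover $t^2=u_i-z$.
Up to a scalar, exactly one non-zero flat function $p_i$ is odd in $t$.
We have $(p_i,p_i)_z\neq0$, and the monodromy around the hypersurface is $s_{p_i}$.
\end{lemma}
\begin{proof}
On the double cover the covariant metric is
$$
\frac{4\,dt^2}{f_i}+\sum_{j\neq i}\frac{du_j^2}{f_j(u_j-z)}\,.
$$
It is holomorphic and non-degenerate, hence flat also at $t=0$.
The map $t\mapsto-t$ is an isometric involution which fixes a hypersurface.
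In flat coordinates centered at a fixed point it is therefore an orthogonal reflection.
\end{proof}

\section{The symbol of a rational Poisson structure}\label{sec:3}

In this section $H=H_z$, for a rational pencil and a fixed $z$. We write $g=g_z$ and $\pi=\pi_2-z\pi_1$,
and we often omit the argument $u$.

\subsection{Variations of the symbol}\label{sec:3.1}

For $v\in\mb C^\ell$ and a variable $\kappa$, let
$\partial_{v,\kappa}=\sum_{i,\,n\geq0}v_i\kappa^n\,\partial/\partial u_i^{(n)}$.
Let $H(k)$ be the symbol of $H$, and set
$$
\pi(v,\kappa;k)=\partial_{v,\kappa}H(k)\big|_0\,,\qquad
\pi(v,\kappa;w,\mu;k)=\partial_{v,\kappa}\partial_{w,\mu}H(k)\big|_0\,,
$$
where $|_0$ means that all $u_i^{(n)}$, $n\geq1$, are replaced with $0$.
These are formal power series in $k,\kappa,\mu$.
If a constant field $u$ is varied in the direction $ve^{\kappa x}$, the variation of $H$
sends $\xi e^{kx}$ to $\pi(v,\kappa;k)\xi\,e^{(k+\kappa)x}$.

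\begin{lemma}\label{lem:rational}
There is a polynomial $q(k)$ with coefficients holomorphic on $M$, even, independent of $z$, and with $q(0)$ nowhere zero,
which has the following property.
The series $\pi(k)$, $\pi(v,\kappa;k)$ and $\pi(v,\kappa;w,\mu;k)$ are rational functions of $k,\kappa,\mu$.
Their denominators are products of factors taken, respectively, from the first one, the first two, and all four of
$$
q(k)\,,\quad q(k+\kappa)\,,\quad q(k+\mu)\,,\quad q(k+\kappa+\mu)\,.
$$
\end{lemma}
\begin{proof}
It suffices to treat $H_1$ and $H_2$ separately, so let $H=AB^{-1}$.
Denote the symbols of $A$ and $B$ on constant fields, and their variations, by the same letters.
Varying the identity $HB=A$ we get
\begin{align*}
\pi(k)B(k)&=A(k)\,,\\
\pi(v,\kappa;k)B(k)&=A(v,\kappa;k)-\pi(k+\kappa)B(v,\kappa;k)\,,\\
\pi(v,\kappa;w,\mu;k)B(k)&=A(v,\kappa;w,\mu;k)-\pi(k+\kappa+\mu)B(v,\kappa;w,\mu;k)\\
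&\quad-\pi(v,\kappa;k+\mu)B(w,\mu;k)-\pi(w,\mu;k+\kappa)B(v,\kappa;k)\,.
\end{align*}
So we can take $q(k)=\det B(k)\det B(-k)$.
\end{proof}

We say that $k\in\mb C$ is \emph{regular} at a point $u$ if $q(k)\neq0$ there.
The value $0$ is regular. For a pencil of finite order we may take $q=1$.

\subsection{A Lie bracket on exponential solutions}\label{sec:3.2}

Fix $u\in M$. We regard $\xi e^{kx}$ as a vector $\xi\in\mb C^\ell$ with \emph{momentum} $k$.
Given $\xi_1,\xi_2$ with regular momenta $k_1,k_2$,
we define the vector $[\xi_1,\xi_2]$, with momentum $k_1+k_2$, by
\begin{equation}\label{eq:bracket}
v\cdot[\xi_1,\xi_2]=\xi_1\cdot\pi(v,-k_1-k_2;k_2)\,\xi_2\qquad\text{for all }v\in\mb C^\ell\,.
\end{equation}
Since $H^*=-H$, this bracket is skewsymmetric.
For regular $k$, let $\mf n_k=\Ker\pi(k)$, its elements being given momentum $k$.
Note that $\mf n_0=\mb C^\ell$.

\begin{lemma}\label{lem:lie}
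\begin{enumerate}[(a)]
\item If $k_1,k_2,k_3$ are regular and $k_1+k_2+k_3=0$, then, for all $\xi_j$ with momenta $k_j$,
\begin{equation}\label{eq:J0}
\sum_{\text{\rm cyc}}\ [\xi_1,\xi_2]\cdot\pi(k_3)\xi_3=0\,.
\end{equation}
\item If $k_1$, $k_2$ and $k_1+k_2$ are regular, then $[\mf n_{k_1},\mf n_{k_2}]\subset\mf n_{k_1+k_2}$.
\item If $k_1,k_2,k_3$ and their pairwise sums are regular, then
$\sum_{\text{\rm cyc}}[[\xi_1,\xi_2],\xi_3]=0$ for all $\xi_j\in\mf n_{k_j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In \eqref{eq:jacobi} replace $\xi_j$ with $\xi_je^{k_jx}$, and $u$ with $u+\epsilon ve^{\kappa x}$, where $\epsilon^2=0$.
A total derivative gives zero when the total momentum is zero.
At order $\epsilon^0$ we get \eqref{eq:J0}.
At order $\epsilon^1$, with $\kappa=-k_1-k_2-k_3$, we get
\begin{equation}\label{eq:J1}
\sum_{\text{cyc}}\Big(v\cdot[[\xi_1,\xi_2],\xi_3]
+\xi_1\cdot\pi\big(v,\kappa;\pi(k_3)\xi_3,k_3;k_2\big)\xi_2\Big)=0\,.
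\end{equation}
Both are identities of formal power series in the momenta, hence of rational functions.
By Lemma \ref{lem:rational}, their denominators do not vanish under the assumptions of (a) and (c), respectively.
This proves (a) and (c).
For (b), take $\xi_1\in\mf n_{k_1}$, $\xi_2\in\mf n_{k_2}$ and an arbitrary $\xi_3$ in \eqref{eq:J0},
and use $\pi(k_3)^T=-\pi(k_1+k_2)$.
\end{proof}

\subsection{Basic Lemma}\label{sec:3.3}

We denote by a dot the derivative with respect to $k$.
Let $\alpha(u)$ be a germ of a holomorphic function whose values are non-zero, regular, simple zeros of $\det\pi(u,k)$.
Then $-\alpha$ has the same properties.
The spaces $\mf n_{\pm\alpha}$ are one-dimensional. Since the zero is simple,
they have generators $E_{\pm\alpha}$, holomorphic in $u$, such that
\begin{equation}\label{eq:norm}
E_{-\alpha}\cdot\dot\pi(\alpha)E_\alpha=E_\alpha\cdot\dot\pi(-\alpha)E_{-\alpha}=1\,.
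\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item We have $[E_\alpha,E_{-\alpha}]=d\alpha$, and $[\zeta,E_\alpha]=(d\alpha\cdot g\zeta)\,E_\alpha$ for every $\zeta\in\mf n_0$.
\item The function $\alpha$ is flat.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $E=E_\alpha$, and let $F$ be the row $E_{-\alpha}^T$. Thus $\pi(\alpha)E=0$ and $F\pi(\alpha)=0$.
Differentiate $\pi(u,\alpha(u))E(u)=0$ along $v\in\mb C^\ell$ and multiply by $F$. By \eqref{eq:norm},
\begin{equation}\label{eq:dalpha}
F\,\pi(v,0;\alpha)\,E=-v\cdot d\alpha\,.
\end{equation}
By \eqref{eq:bracket} this says that $[E_{-\alpha},E_\alpha]=-d\alpha$.
By Lemma \ref{lem:lie}(b), $[E,\zeta]=wE$ for some function $w(u)$.
Apply \eqref{eq:J0} to $E_{-\alpha},E_\alpha,\zeta$, with momenta $-\alpha-t,\alpha,t$.
The coefficient of $t$ is $-d\alpha\cdot g\zeta-w$. Hence
\begin{equation}\label{eq:w}
w=-d\alpha\cdot g\zeta\,,
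\end{equation}
which proves (a).

To prove (b), fix a constant $\zeta$, and let $P=H\zeta$, $T=D_P$, $S=T^*$.
Expand the symbols of $H$, $T$ and $S$ according to the degree of their coefficients in $\mc V$, not counting $k$:
$$
H(k)=\pi+\pi_{(1)}+\dots\,,\qquad T(k)=T_0+T_1+\dots\,,\qquad S(k)=S_0+S_1+\dots\,.
$$
We have $T_0(k)v=\pi(v,k;0)\zeta$ and $S_0(k)=T_0(-k)^T$.
The terms $\pi_{(1)}$ and $T_1v$ are the coefficients of $\mu$ in $\pi(u',\mu;k)$ and in $\pi(v,k;u',\mu;0)\zeta$,
and $S_1(k)=T_1(-k)^T+\partial\dot S_0(k)$.
Here and below $\partial$ acts on symbols with $k$ fixed.
By Lemma \ref{lem:rational}, all these terms are rational in $k$ and have no pole at $k=\alpha$.
The components of degree $0$ and $1$ of \eqref{eq:preserve} are
\begin{align}
0&=T_0\pi+\pi S_0\,,\label{eq:deg0}\\
\pi(P^{[1]},0;k)&=T_0\pi_{(1)}+\pi_{(1)}S_0+T_1\pi+\pi S_1+\dot T_0\,\partial\pi+\dot\pi\,\partial S_0\,,\label{eq:deg1}
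\end{align}
where $P^{[1]}=H^{[1]}\zeta$.

From now on we evaluate at $k=\alpha$.
By \eqref{eq:bracket}, $S_0(k)\xi=[\xi,\zeta]$ for $\xi$ with momentum $k$.
So part (a), applied to $\alpha$ and to $-\alpha$, gives $S_0E=wE$ and $FT_0=-wF$.
Multiply \eqref{eq:deg1} by $F$ on the left and by $E$ on the right.
The first four terms of the right side contribute zero, and by \eqref{eq:dalpha} we get
\begin{equation}\label{eq:sandwich}
-P^{[1]}\cdot d\alpha=F\dot T_0\,(\partial\pi)E+F\dot\pi\,(\partial S_0)E\,.
\end{equation}
Differentiating \eqref{eq:deg0} once and twice in $k$, we obtain
\begin{equation}\label{eq:aux}
F\dot T_0\,\pi=F\dot\pi\,(w-S_0)\,,\qquad F(\dot T_0\dot\pi+\dot\pi\dot S_0)E=0\,.
\end{equation}
By the second identity, in \eqref{eq:sandwich} we may replace $\partial$ with the total derivative
$\bar\partial=\partial+(\partial\alpha)\frac{\partial}{\partial k}$ along $k=\alpha(u)$.
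Now
$$
(\bar\partial\pi)E=-\pi\,\partial E\,,\qquad
(\bar\partial S_0)E=(\partial w)E+(w-S_0)\,\partial E\,.
$$
By the first identity in \eqref{eq:aux} the terms containing $\partial E$ cancel,
and the right side of \eqref{eq:sandwich} equals $\partial w$.
In view of \eqref{eq:w}, we have shown that
$$
\partial(d\alpha\cdot g\zeta)=d\alpha\cdot H^{[1]}\zeta\,.
$$
On the other hand, $H^{[1]}$ is a skewadjoint first order operator with leading coefficient $g$, so that
$\partial(d\alpha\cdot g\zeta)=d\alpha\cdot H^{[1]}\zeta+\zeta\cdot H^{[1]}(d\alpha)$.
Therefore $\zeta\cdot H^{[1]}(d\alpha)=0$ for every $\zeta$.
\end{proof}

\section{The root system}\label{sec:4}

\subsection{Definition of the roots}\label{sec:4.1}

Consider a rational dispersive pencil.
The function $D$ in \eqref{eq:D} is now rational in $k$ and holomorphic at $k=0$, so the series \eqref{eq:lambda} converge.
Near the hypersurface $z=u_i$ in $M\times\mb C$, the equation $D=0$ has exactly two small solutions $k=\pm\alpha_i(u,z)$, and
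\begin{equation}\label{eq:alphai}
\alpha_i^2=\frac{z-u_i}{3f_ic_i}\,\big(1+O(z-u_i)\big)\,.
\end{equation}
Off this hypersurface they are simple zeros of $D$, and a loop around it interchanges them.

\begin{definition}\label{def:roots}
The \emph{roots} of the pencil are the germs, at a generic base point of $M\times\mb C$,
obtained from $\alpha_1,\dots,\alpha_\ell$ by analytic continuation. We denote the set of roots by $\Delta$.
\end{definition}

Every root is a simple zero of $D$ and depends on $z$. In particular $\Delta$ is finite.
Let $\mb F$ be the field of meromorphic functions on $M$.
The coefficients of $\prod_{\alpha\in\Delta}(k-\alpha)$ are single valued and algebraic over $\mb F(z)$, so they lie in $\mb F(z)$.
Let $Q\in\mb F[z][k]$ be the primitive polynomial obtained by clearing their denominators.

\subsection{The main result on roots}\label{sec:4.2}

\begin{theorem}\label{thm:roots}
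For every rational dispersive pencil the following holds.
\begin{enumerate}[(a)]
\item The roots are all the solutions $k$ of $D=0$ which depend on $z$.
For generic $u$, a branch of a root tends to $0$ as $z\to z_0\in\mb C\cup\{\infty\}$
only if $z_0=u_i$ for some $i$ and the branch is $\pm\alpha_i$.
\item For fixed $z$ the roots are flat functions, and
$(\alpha_i,\alpha_i)_z=-1/(12\,c_i(z))$. In particular, the central invariants are algebraic functions.
\item For fixed generic $z$, the form $(\cdot\,,\cdot)_z$ is non-degenerate on the span of $\Delta$,
and $\Delta$ is a reduced crystallographic root system, of rank at most $\ell$, with reflections $s_\alpha$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Gauss' lemma $Q$ divides the numerator of $D$, so its degree in $z$ is at most $\ell$.
The polynomial $Q(u,0,z)$ is non-zero, and it vanishes at $z=u_1,\dots,u_\ell$ by \eqref{eq:alphai}. Hence
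\begin{equation}\label{eq:Q}
\deg_zQ=\ell\,,\qquad Q(u,0,z)=Q_0(u)\prod_{i=1}^\ell(z-u_i)\,,\quad Q_0\neq0\,.
\end{equation}
Thus $D/Q$ does not depend on $z$, which is the first claim of (a).
If a root tends to $0$ at a finite $z_0$, then $z_0=u_i$ by \eqref{eq:Q}, and the only small solutions there are $\pm\alpha_i$.
If a root tended to $0$ at infinity, then dividing the equation $Q=0$ by $z^\ell$ would give $Q_0=0$.
This proves (a).

The zeros of the polynomial $q$ of Lemma \ref{lem:rational} do not depend on $z$.
So any germ that depends on $z$, in particular any root, takes regular values at generic points $(u,z)$.
By Lemma \ref{lem:basic}(b) the roots are flat.
Therefore
$$
(\alpha_i,\alpha_i)_z=\sum_jf_j\,(u_j-z)\Big(\frac{\partial\alpha_i}{\partial u_j}\Big)^2
$$
does not depend on $u$, and we compute it by letting $u_i\to z$.
By \eqref{eq:alphai}, the term $j=i$ tends to $-1/(12c_i(z))$ and the other terms tend to $0$.
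This proves (b). By continuation, $(\alpha,\alpha)_z\neq0$ for all $\alpha\in\Delta$ and generic $z$.

Now let $\alpha,\beta\in\Delta$. We claim that $s_\alpha\beta\in\Delta$,
that $\beta$ is proportional to $\alpha$ only if $\beta=\pm\alpha$, and that
$$
N=\frac{2(\beta,\alpha)_z}{(\alpha,\alpha)_z}\in\mb Z\,.
$$
These properties are preserved by simultaneous continuation of $\alpha$ and $\beta$.
So we may assume that $\alpha=\alpha_i$, and that the base point is close to a generic point of the hypersurface $z=u_i$.
A small loop around this hypersurface permutes $\Delta$. By Lemma \ref{lem:reflection} it acts as $s_\alpha$.
This gives the first claim.
A multiple of $\alpha_i$ vanishes on the hypersurface, so the second claim follows from (a).

To prove that $N\in\mb Z$, consider the germs $\gamma_j=\beta+j\alpha$, $j\in\mb Z$.
Suppose first that some $\gamma_j$ does not depend on $z$.
The small loop can be taken with $u$ fixed, so $s_\alpha\gamma_j=\gamma_j$.
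Hence $(\gamma_j,\alpha)_z=0$, and $N=-2j$.

Suppose next that every $\gamma_j$ depends on $z$.
Choose $(u,z)$ outside a countable union of proper analytic subsets,
so that $\alpha$ and all the $\gamma_j$ are regular there, and Lemma \ref{lem:basic} applies to $\alpha$ and $\beta$.
The space
$$
\mf m=\bigoplus_{j\in\mb Z}\mf n_{\gamma_j}
$$
is finite-dimensional, because $\det\pi$ has finitely many zeros.
By Lemma \ref{lem:basic}(a), the elements
$$
E_\alpha\,,\qquad \frac{2\,d\alpha}{(\alpha,\alpha)_z}\,,\qquad \frac{2\,E_{-\alpha}}{(\alpha,\alpha)_z}
$$
satisfy the relations of an $\mf{sl}_2$-triple $e,h,f$.
By Lemma \ref{lem:lie}(b) their brackets preserve $\mf m$,
and by Lemma \ref{lem:lie}(c) they define a representation of $\mf{sl}_2$ on $\mf m$.
Indeed, the only momenta and sums of momenta which occur are $0$, $\pm\alpha$ and the $\gamma_j$.
By Lemma \ref{lem:basic}(a), applied to $\beta$, the vector $E_\beta\in\mf m$ has weight $N$. Hence $N\in\mb Z$.

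Thus $\Delta$ is a reduced root system in its span.
The radical of the form on this span is fixed by all $s_\alpha$, and a Weyl group fixes no non-zero vector.
So the form is non-degenerate on the span. Since the constants are orthogonal to all flat functions, the rank is at most $\ell$.
\end{proof}

\section{Classification of rational deformations of exact pairs}\label{sec:5}

\subsection{Periods and monodromy}\label{sec:5.1}

The pair $(g_1,g_2)$ is called \emph{exact} if there is a vector field $e$ with $\Lie_eg_2=g_1$ and $\Lie_eg_1=0$.
For example, the flat metric and the intersection form of a Frobenius manifold form an exact pair,
$e$ being the unit field \cite{Dub96}.
For an exact pair $e(u_i)=1$ for all $i$, and $g_z$ is invariant under $\partial_z+e$, where $\partial_z=\partial/\partial z$.

A \emph{period} is a function $p(u,z)$ which is flat for each $z$ and satisfies $(\partial_z+e)p=0$.
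The periods form a local system of rank $\ell+1$ on the complement of the hypersurfaces $z=u_i$ in $M\times\mb C$.
Restriction to a fixed $z$ identifies them with the flat functions, and the form $(\cdot\,,\cdot)_z$ on periods does not depend on $z$.
Let $W$ be the monodromy group of this local system.
By Lemma \ref{lem:reflection}, it is generated by the reflections in periods $p_1,\dots,p_\ell$ and in their continuations.

We say that the monodromy is \emph{irreducible} if $W$ acts irreducibly on the periods modulo constants.
For a Frobenius manifold the Gram matrix of the $p_i$ is, up to normalization, the symmetrized Stokes matrix \cite{Dub99}.
So the monodromy is irreducible if that matrix is non-degenerate and indecomposable.

\begin{proposition}\label{prop:weyl}
If an exact pair has a rational dispersive deformation, then $W$ is the Weyl group of $\Delta$.
\end{proposition}
\begin{proof}
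By Theorem \ref{thm:roots}(b) and Lemma \ref{lem:reflection}, $\alpha_i=\varphi_i(z)p_i$ for some function $\varphi_i$.
Hence, up to factors depending only on $z$, the roots are the continuations of the $p_i$. So $W$ is generated by the $s_\alpha$, $\alpha\in\Delta$.
These reflections fix the orthogonal complement of the span of $\Delta$ pointwise,
and this complement is transversal to the span by Theorem \ref{thm:roots}(c).
\end{proof}

\subsection{Three families of pencils of finite order}\label{sec:5.2}

Let $W$ be an irreducible Weyl group of rank $\ell$ with Coxeter number $h$.
Let $\mf h$ be its reflection representation, and $g$ an invariant contravariant metric on $\mf h$.
Choose basic invariants $I_1,\dots,I_\ell$ of degrees $2=d_1\leq\dots\leq d_\ell=h$, with $I_1(x)=(x,x)$.
Recall that $d_j<h$ for $j<\ell$.
We use the $I_j$ as coordinates on the regular part of $\mf h/W$, and we let $e_0=\partial/\partial I_\ell$.
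We need the following known results.

\begin{theorem}\label{thm:DS}
\begin{enumerate}[(a)]
\item {\rm(\cite{Sai93,Dub96})} The metric $\eta=\Lie_{e_0}g$ is non-degenerate, and $\Lie_{e_0}\eta=0$.
The pair $(\eta,g)$ comes from a Frobenius manifold. It is semisimple at generic points, and its monodromy group is $W$.
\item {\rm(\cite{DS85,DLZ08})} Let $\mf g$ be a simple Lie algebra with Weyl group $W$.
Its Drinfeld-Sokolov pencil is a deformation of $(\eta,g)$ of finite order.
Its central invariants are non-zero constants, proportional to the squared lengths of the simple coroots of $\mf g$.
\end{enumerate}
\end{theorem}

We allow multiplication of $H_1$ and of $H_2$ by non-zero constants,
and the rescaling $H_a^{[j]}\mapsto t^{j-1}H_a^{[j]}$, which multiplies all central invariants by $t^2$.
The pencils so obtained from Theorem \ref{thm:DS}(b) form \emph{family} (I).

\emph{Family} (II) is defined for $\ell\geq2$.
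Write a pencil of family (I) in its standard fields $w=(w_1,\dots,w_\ell)^T$, where $L=w_1=I_1/2$ is the Virasoro field.
The functional $\int L$ generates translations for $H_2$ and is a Casimir for $H_1$.
So the first column of $H_z$ is $w'+Y\partial$, where $Y$ is a column of differential operators of degree at most one in $z$.
The first entry of this column is $L\partial+\partial\circ L+c\,\partial^3$, with $c\in\mb C$.
The reciprocal transformation $ds=L\,dx$ takes $H_z$ to the pencil (see \cite{LZ11,LSV23})
$$
\widetilde H_z=\Lambda H_z\Lambda^*\circ L\,,\qquad
\Lambda=1-y\,\partial^{-1}(1,0,\dots,0)\,,\qquad y=w'/L\,,
$$
in which one substitutes $\partial=L\partial_s$.
When the product is expanded, the four terms containing $\partial^{-1}$ cancel, and
$$
\widetilde H_z=\big(H_z+Y\circ y^T-yY^*-c\,y\,\partial\circ y^T\big)\circ L\,.
$$
So $\widetilde H_z$ has finite order.
Its symbol on constant fields is $L\,\pi(Lk)$, and its metric is $L^2g_z$.
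By \eqref{eq:lambda} its central invariants are those of $H_z$.
The inversion $x\mapsto x/L$ of $\mf h$ identifies $L^2g$ with $g$, and $e_0$ with a constant multiple of $I_1^he_0$.
Hence, up to a constant factor in $H_1$, this pencil is a deformation of the exact pair with $g_2=g$ and $e=I_1^he_0$.
Its roots are the linear functions $\alpha(x/L)$, where $\alpha(x)$ are the roots of $H_z$.
In the case of Frobenius manifolds, this operation is Dubrovin's inversion \cite{Dub96}.

\emph{Family} (III) is defined for $\ell=1$. It consists of the pencils
$$
H_1=f\partial-b\,\partial^3\,,\qquad H_2=f\big(u\partial+\tfrac12u'\big)+a\,\partial^3\,,
$$
where $f,a,b\in\mb C$, $f\neq0$ and $(a,b)\neq(0,0)$.
Their central invariant is $(a+bu)/(3f^2)$.

\subsection{The classification theorem}\label{sec:5.3}

\begin{theorem}\label{thm:class}
Consider a dispersive deformation of an exact pair with irreducible monodromy.
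Near a generic point of $M$ the following conditions are equivalent:
\begin{enumerate}[$(i)$]
\item it is Miura equivalent to a pencil of finite order;
\item it is Miura equivalent to a rational pencil;
\item it is Miura equivalent to a pencil of one of the families {\rm(I)}, {\rm(II)}, {\rm(III)}.
\end{enumerate}
\end{theorem}

The implications $(iii)\Rightarrow(i)\Rightarrow(ii)$ are clear.
To prove that $(ii)$ implies $(iii)$, we fix a rational dispersive deformation of an exact pair with irreducible monodromy.
By Proposition \ref{prop:weyl}, $\Delta$ is irreducible of rank $\ell$, with Weyl group $W$.
We shall use the following result.

\begin{theorem}[\cite{Kam15}, see also \cite{KS19}]\label{thm:kam}
Let $v\in\mf h$ be an eigenvector of an element of $W$, whose eigenvalue is a primitive $b$-th root of unity.
Then at least $b\ell$ roots do not vanish on $v$, and their number is exactly $b\ell$ only if $b=h$.
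\end{theorem}

\begin{lemma}\label{lem:constant}
There are a root system $\Delta_0$, consisting of periods, and a rational function $c(z)$,
such that $\Delta=c(z)^{-1/2}\Delta_0$.
Each central invariant is a constant multiple of $c$.
\end{lemma}
\begin{proof}
Write each root as $\alpha=\varphi_\alpha(z)p_\alpha$, where $p_\alpha$ is a period.
The function $\varphi_\alpha$ is algebraic, since $(\alpha,\alpha)_z$ is.
Cartan numbers do not depend on $z$, so $\varphi_\alpha/\varphi_\beta$ is constant whenever $(\alpha,\beta)_z\neq0$.
Since $\Delta$ is irreducible, we get $\Delta=\varphi(z)\Delta_0$, with $\Delta_0$ a root system consisting of periods.

Continuation along a loop preserves $\Delta$. It also preserves $\Delta_0$, on which it acts through $W$.
So it replaces $\varphi$ with a function $\widetilde\varphi$ such that $\widetilde\varphi\Delta_0=\varphi\Delta_0$.
As $\Delta_0$ is reduced, $\widetilde\varphi=\pm\varphi$.
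Hence $c=\varphi^{-2}$ is single valued and algebraic, that is, rational.
The last claim follows from Theorem \ref{thm:roots}(b).
\end{proof}

Let $\mf h$ be the dual of the span of $\Delta_0$.
The periods in $\Delta_0$ are the components of a multivalued map $x(u,z)$ to $\mf h$, with monodromy $W$.
For every $W$-invariant polynomial $I$, the function $I(x(u,z))$ is single valued and algebraic in $z$.
By Lemma \ref{lem:reflection} it is bounded near $z=u_i$. Therefore it is a polynomial in $z$.

\begin{lemma}\label{lem:growth}
The functions $I_j(x(u,z))$, $j<\ell$, do not depend on $z$, and $I_\ell(x(u,z))$ has degree at most $1$ in $z$.
The function $c$ is constant if $\ell\geq2$, and it is a polynomial of degree at most $1$ if $\ell=1$.
\end{lemma}
\begin{proof}
Fix a generic $u$.
At a pole of $c$ all the roots would vanish, contrary to Theorem \ref{thm:roots}(a).
So $c$ is a polynomial, of degree $m$, say.

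Consider the polynomial $\delta(z)=\prod_{\alpha\in\Delta_0}\alpha(x(u,z))$.
A non-zero period does not vanish identically in $u$ at any fixed $z$.
Since $u$ is generic, $\delta$ and $c$ have no common zero.
So, by Theorem \ref{thm:roots}(a) and \eqref{eq:alphai}, the zeros of $\delta$ are $u_1,\dots,u_\ell$, and they are simple.

Expand a branch of $x$ in a Puiseux series at $z=\infty$.
Let $\nu(\alpha)$ be the leading exponent of $\alpha(x)$, $\alpha\in\Delta_0$.
We have $\deg\delta=\ell$, and no root tends to $0$ at infinity. Hence
\begin{equation}\label{eq:nu}
\sum_{\alpha\in\Delta_0}\nu(\alpha)=\ell\,,\qquad \nu(\alpha)\geq\frac m2\geq0\,.
\end{equation}
Let $vz^{a/b}$ be the leading term of $x$, where $a,b$ are coprime positive integers.
The monodromy at infinity is an element of $W$ having $v$ as an eigenvector, with eigenvalue a primitive $b$-th root of unity.
Let $N$ be the number of $\alpha\in\Delta_0$ with $\alpha(v)\neq0$. For these, $\nu(\alpha)=a/b$.
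By \eqref{eq:nu} and Theorem \ref{thm:kam},
$$
\ell\ \geq\ N\,\frac ab\ \geq\ a\ell\,.
$$
So $a=1$ and $N=b\ell$, whence $b=h$.
It follows that $I_j(x)=O(z^{d_j/h})$, which proves the first claim.
Moreover $m/2\leq1/h$ by \eqref{eq:nu}, and $h>2$ if $\ell\geq2$.
\end{proof}

We may assume that no $u_i$ vanishes on $M$.
Then $x(u,0)$ is a system of flat coordinates for $g_2$, with values in the regular part of $\mf h$.
It identifies $M$, locally, with an open subset of $\mf h/W$, and $g_2$ with an invariant metric $g$.

\begin{lemma}\label{lem:unit}
Up to a non-zero constant factor, either $e=e_0$, or $\ell\geq2$ and $e=I_1^he_0$.
\end{lemma}
\begin{proof}
The functions $I_j(x(u,z))$ are annihilated by $\partial_z+e$.
So, by Lemma \ref{lem:growth}, $e=\psi e_0$ with $e_0(\psi)=0$.
If $\ell=1$, then $\psi$ is constant. Let $\ell\geq2$.
Write $X\odot X'=X\otimes X'+X'\otimes X$. Then $\Lie_eg=\psi\eta-e_0\odot g(d\psi)$, and
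$$
0=\Lie_e\Lie_eg=-e_0\odot\big(2\psi\,\eta(d\psi)-g(d\psi,d\psi)\,e_0\big)\,.
$$
We have $g(dI_1)=2\sum_jd_jI_j\,\partial/\partial I_j$, and hence $\eta(dI_1)=2h\,e_0$.
Since $\eta$ is non-degenerate, the displayed equation forces $d\psi$ to be proportional to $dI_1$.
Thus $\psi=\psi(I_1)$, and the equation becomes
$$
h\,\psi\,\frac{d\psi}{dI_1}=I_1\Big(\frac{d\psi}{dI_1}\Big)^2\,.
$$
Its solutions are the constants and the multiples of $I_1^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $\ell=1$, then $f_1$ is constant by exactness, and $c_1$ is a polynomial of degree at most $1$ by Lemma \ref{lem:growth}.
By Theorem \ref{thm:central}, the pencil is Miura equivalent to one of family (III).

Let $\ell\geq2$. By Lemma \ref{lem:growth} we may take $c=1$, so that $\Delta=\Delta_0$.
Since $g_1=\Lie_eg_2$, Lemma \ref{lem:unit} shows that $(g_1,g_2)$ is the pair underlying family (I) or family (II) for the group $W$.
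By Theorem \ref{thm:roots}(b), the central invariants are determined by the root system $\Delta_0\subset\mf h^*$.
In view of Theorem \ref{thm:central}, it remains to check that every reduced root system in $\mf h^*$ with Weyl group $W$
is the root system of a pencil of family (I). It is then also the root system of the corresponding pencil of family (II).

The preceding lemmas apply to the pencils of family (I), and they attach to each of them such a root system.
Rescaling the pencil multiplies this root system by an arbitrary non-zero constant.
Up to scaling, $W$ has only one root system in types $A$, $D$, $E$, and it has two, dual to each other, in the other types.
For $\ell\geq3$, the central invariants of the pencils of types $B_\ell$ and $C_\ell$ are not proportional,
by Theorem \ref{thm:DS}(b). So these pencils give the two root systems.
In types $B_2$, $F_4$, $G_2$, the two root systems are interchanged, up to scaling, by an isometry of $\mf h$ normalizing $W$.
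This isometry preserves $g$ and multiplies $e_0$ by a constant. So again both root systems occur.
\end{proof}

\begin{corollary}\label{cor:ADE}
Let $M$ be a semisimple Frobenius manifold with irreducible monodromy.
Near a generic point, its deformation with $c_1=\dots=c_\ell=\frac1{24}$ is Miura equivalent to a pencil of finite order,
or to a rational pencil,
if and only if its pair of metrics is, up to rescaling,
that of the orbit space of a Weyl group of type $A$, $D$ or $E$, or that of the inversion of such an orbit space.
\end{corollary}
\begin{proof}
Every root is conjugate under monodromy to some $\alpha_i$.
So, by Theorem \ref{thm:roots}(b), the $c_i$ are equal constants exactly when all the roots have the same constant length.
Now apply Theorems \ref{thm:class}, \ref{thm:DS} and \ref{thm:central}.
\end{proof}

\begin{remark}\label{rem:examples}
Proposition \ref{prop:weyl} does not require irreducibility.
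It shows that a Frobenius manifold whose monodromy group is not a finite Weyl group has no rational dispersive deformation,
whatever the central invariants.
This applies to the orbit spaces of the Coxeter groups $H_3$, $H_4$ and $I_2(m)$, $m=5$ or $m\geq7$.
It also applies to the quantum cohomology of $\mb P^1$ and of $\mb P^2$, whose monodromy groups are infinite \cite{Dub96,Dub99}.
By \cite{CPS18}, all these manifolds have deformations of infinite order with arbitrary central invariants.
\end{remark}

\begin{remark}\label{rem:limits}
Irreducibility cannot be dropped from Theorem \ref{thm:class}.
In two fields $v,w$, the Kaup-Broer pencil
$$
H_1=\begin{pmatrix}0&\partial\\ \partial&0\end{pmatrix}\,,\qquad
H_2=\begin{pmatrix}2\partial&\partial\circ v-\partial^2\\ v\partial+\partial^2&w\partial+\partial\circ w\end{pmatrix}
$$
deforms an exact pair, and $D=k^2-(z-v)^2+4w$.
Its roots $\pm\sqrt{(z-v)^2-4w}$ form a system of rank $1<\ell$.
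Theorem \ref{thm:roots} holds for such pencils, and also for non-exact pairs, but we do not classify them.
We have not considered pencils with a vanishing central invariant,
nor non-local structures, such as $u'\partial^{-1}\circ u'$, which have no expansion of the form \eqref{eq:1.1}.
\end{remark}

\end{document}
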